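\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cn}{cr}

\title{On the crossing number of the product of two cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Cartesian product of two cycles of lengths $n\ge m\ge 3$ has crossing number $(m-2)n$, as conjectured by Harary, Kainen, and Schwenk in 1973. The same argument shows that $n\ge 4$ pairwise intersecting simple closed curves in the plane, no three of which pass through a point, determine at least $(n-1)(n-2)$ intersection points. This bound is attained by circles, so it gives the exact answer to a problem of Richter and Thomassen.
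\end{abstract}

\section{Introduction}

In a \emph{drawing} of a graph, the vertices are distinct points of the plane, and each edge is a curve that joins its endpoints and avoids the other vertices. Drawings are assumed to be in \emph{general position}: apart from the vertices, there are finitely many multiple points, and at each of them exactly two strands cross. The \emph{crossing number} $\cn(G)$ is the least number of crossings in a drawing of $G$. Two edges with no common endpoint are \emph{independent}.

The product $C_m\times C_n$ has vertices $v_{ab}$, where $a\in\mathbb Z_n$ and $b\in\mathbb Z_m$. Its edges form $n$ \emph{red} cycles $A_a=v_{a1}v_{a2}\ldots v_{am}$ and $m$ \emph{blue} cycles $B_b=v_{1b}v_{2b}\ldots v_{nb}$. Draw the blue cycles as concentric circles, and draw each red cycle as a radial path together with one returning edge. This shows that
\begin{equation}\label{upper}
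\cn(C_m\times C_n)\le (m-2)n.
\end{equation}
Harary, Kainen, and Schwenk~\cite{HKS} conjectured that equality holds whenever $n\ge m\ge 3$.
\smallskip

The conjecture was proved for $m=3$ by Ringeisen and Beineke~\cite{RB}, and for $m=4$ by Beineke and Ringeisen~\cite{BR} and Dean and Richter~\cite{DR}. A series of papers, including \cite{RT,KRS,RS,AR}, extended it to $m\le 7$. Glebsky and Salazar~\cite{GS} proved it for $n\ge m(m+1)$, which leaves finitely many values of $n$ for each $m\ge 8$. Among the general lower bounds are $(m-2)n/2$, due to Juarez and Salazar~\cite{JS}, and $(0.8-\varepsilon)mn$ for large $m$, due to Salazar and Ugalde~\cite{SU}. We settle all remaining cases.

\begin{theorem}\label{main}
For all $n\ge m\ge 3$, we have $\cn(C_m\times C_n)=(m-2)n$.
\end{theorem}

The proof is by induction, and it uses the known cases $m=3$ and $m=4$ as its base.
\smallskip

In their work on $C_5\times C_5$, Richter and Thomassen~\cite{RT} asked how few intersection points $n$ pairwise intersecting simple closed curves can have, if no three of them pass through a point. Two curves that cross have at least two common points, but two curves that \emph{touch} have only one. They proved a lower bound of $(3/4-o(1))n^2$ and conjectured that $(1-o(1))n^2$ is the truth. Mubayi~\cite{Mu} raised the constant to $4/5$. Pach, Rubin, and Tardos~\cite{PRT} proved the conjecture by means of a crossing lemma for curves, which gives the bound
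\begin{equation}\label{prt}
n^2-O\left(\frac{n^2}{(\log\log n)^{1/12}}\right).
\end{equation}
Even the strongest possible form of that lemma would only reduce the error term to $O(n^2/\log n)$. More is known if any two curves meet at most twice. In this case there are $O(n)$ touching pairs~\cite{ANPPSS}, and in fact at most $2n-2$, by the solution~\cite{ADKPR} of Gr\"unbaum's conjecture on digons~\cite{Gr}. Our method gives the exact answer for arbitrary curves.

\begin{theorem}\label{curves}
Any $n$ pairwise intersecting simple closed curves in the plane, no three of which pass through a point, determine at least $(n-1)(n-2)$ intersection points.
\end{theorem}

A well-known arrangement shows that this is tight for every $n\ge 4$. Regard the lines $y=0$ and $y=1$ as circles that touch at infinity. Add $n-2$ circles of diameter $1$ with centers $(c_i,1/2)$, where $0=c_1<\cdots<c_{n-2}=1$. Exactly $2n-2$ pairs touch, and all other pairs cross twice. After an inversion, we have $n$ circles with $n(n-1)-(2n-2)=(n-1)(n-2)$ intersection points.
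\smallskip

Both proofs bear some resemblance to the work of Fox, Pach, and Suk~\cite{FPS} on separated multigraphs. They pass to a random set of vertices for which the relevant lenses are empty. Then they bound what is left by flipping a bipartite drawing and applying the Hanani--Tutte theorem. We also empty the lenses and finish with a flipped parity argument. However, sampling loses constant factors, which an exact result does not allow. Instead, we assign weights to the objects in a lens and call the lens empty if these weights add up to zero. Emptying a lens then costs two linear equations, which are paid for by its two crossings.

The weights are the stresses of bipartite rigidity theory~\cite{KNN}. The idea of working over a field of rational functions in characteristic $2$, and of differentiating a quadratic form to show that it has no zeros, is due to Papadakis and Petrotou~\cite{PP}. Parity arguments were applied to touching curves in~\cite{ANPPSS,ADKPR}. The induction by deleting a cycle goes back to~\cite{RB}, and the passage from $C_m\times C_n$ to systems of curves to~\cite{RT}.
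\smallskip

Section~\ref{secmain} contains the proof of Theorem~\ref{main}. In Section~\ref{seccurves}, we deduce Theorem~\ref{curves} from one of its lemmas.

We may and do assume that all curves are polygonal. For two curves or arcs $C$ and $C'$, we write $\cn(C,C')$ for the number of points at which they cross.

\section{Proof of Theorem \ref{main}}\label{secmain}

We start with a weighted form of the Hanani--Tutte theorem. Let $m,n\ge 3$, and let
$$F=\mathbb F_2(x_1,\ldots,x_n,y_1,\ldots,y_m)$$
be the field of rational functions in $n+m$ variables over the field with two elements. The indices $a,a'$ always run from $1$ to $n$, and $b,b'$ from $1$ to $m$. A \emph{stress} is an $n\times m$ matrix $\omega$ over $F$ such that
$$\sum_b\omega_{ab}=\sum_b\omega_{ab}y_b=0\ \text{ for every } a,\qquad
\sum_a\omega_{ab}=\sum_a\omega_{ab}x_a=0\ \text{ for every } b.$$
Let $D$ be a drawing of $K_{n,m}$, whose edges we denote by $ab$ and allow to cross themselves. Put
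$$Q_D(\omega)=\sum_{a<a'}\ \sum_{b\ne b'}\omega_{ab}\,\omega_{a'b'}\,(x_a+x_{a'})(y_b+y_{b'})\,\cn(ab',a'b)\ \in F.$$
Note the flip: the weights of $ab$ and $a'b'$ are multiplied by the number of crossings between $ab'$ and $a'b$.

\begin{lemma}\label{parity}
The stresses form a vector space of dimension $(m-2)(n-2)$. For every drawing $D$ of $K_{n,m}$ and every nonzero stress $\omega$, we have $Q_D(\omega)\ne 0$.
\end{lemma}

\begin{proof}
Fix a stress $\omega$, and let $w=\omega_{ab}\omega_{a'b'}(x_a+x_{a'})(y_b+y_{b'})$. This expression vanishes if $a=a'$ or $b=b'$, and it does not change when $(a,b)$ and $(a',b')$ are exchanged. Moreover, its sum over any one of the four indices is zero.

First we show that $Q_D(\omega)$ does not depend on $D$, by the classical argument of van Kampen and Tutte~\cite{vK,Tu}. Let $D'$ be another drawing. After a homeomorphism and a small perturbation, $D$ and $D'$ have the same vertices and their edges are in general position. The two drawings of an edge $e$ form a closed curve. Let $h(e,v)$ be the parity of its winding number around a vertex $v$, with $h(e,v)=0$ if $v$ is an endpoint of $e$. Redraw two independent edges $ab'$ and $a'b$ one after the other. Modulo $2$, the number of crossings between them changes by
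$$h(ab',a')+h(ab',b)+h(a'b,a)+h(a'b,b').$$
The last two terms arise from the first two by exchanging $(a,b)$ and $(a',b')$. Hence
$$Q_D(\omega)+Q_{D'}(\omega)=\sum_{a,b,a',b'}w\cdot\big(h(ab',a')+h(ab',b)\big).$$
This is zero, because $h(ab',a')$ does not depend on $b$, and $h(ab',b)$ does not depend on $a'$.

Thus, we can place the two vertex classes in increasing order on two parallel lines and draw the edges as segments. For $a<a'$, the edges $ab'$ and $a'b$ cross if and only if $b<b'$. Therefore,
\begin{equation}\label{layer}
Q_D(\omega)=\sum_{a<a'}\ \sum_{b<b'}\omega_{ab}\,\omega_{a'b'}\,(x_a+x_{a'})(y_b+y_{b'}).
\end{equation}

Let $U=\{p\in F^n:\sum_a p_a=\sum_a p_ax_a=0\}$. This space has a basis $p^3,\ldots,p^n$, where the only nonzero coordinates of $p^i$ are
$$p^i_1=x_2+x_i,\qquad p^i_2=x_1+x_i,\qquad p^i_i=x_1+x_2.$$
The bilinear form $\varphi(p,p')=\sum_{a<a'}p_ap'_{a'}(x_a+x_{a'})$ is symmetric on $U$, since
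$$\varphi(p,p')+\varphi(p',p)=\sum_{a,a'}p_ap'_{a'}(x_a+x_{a'})=0.$$
Also, $\varphi(p^i,p^i)$ is a sum of three equal terms, so that
$$\varphi(p^i,p^i)=(x_1+x_2)(x_1+x_i)(x_2+x_i).$$
Define a space $V\subset F^m$, its basis $q^3,\ldots,q^m$, and a form $\psi$ in the same way, using the variables $y_b$. The space of stresses is $U\otimes V$, which gives its dimension.

Write $\omega=\sum_{i,j\ge 3}\lambda_{ij}\,p^i\otimes q^j$. By (\ref{layer}), $Q_D(\omega)$ is the value of the symmetric form $\varphi\otimes\psi$ at $(\omega,\omega)$. In characteristic $2$ the mixed terms cancel, and we get
$$Q_D(\omega)=\sum_{i,j\ge 3}\lambda_{ij}^2\,\varphi(p^i,p^i)\,\psi(q^j,q^j).$$
Every partial derivative of a square in $F$ is zero. Consequently, for $i,j\ge 3$,
$$\frac{\partial^2 Q_D(\omega)}{\partial x_i\,\partial y_j}=\lambda_{ij}^2\,(x_1+x_2)^2(y_1+y_2)^2.$$
If $Q_D(\omega)=0$, then all $\lambda_{ij}$ vanish, and $\omega=0$.
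\end{proof}

For $m=n=3$, all coefficients $w$ occurring in $Q_D(p^3\otimes q^3)$ are equal. In this case, the lemma is the familiar fact that every drawing of $K_{3,3}$ has an odd number of crossings between independent edges.
\smallskip

We will apply the lemma to the following variant of the curve systems of~\cite{RT}.

\begin{definition}
A \emph{mesh} consists of red closed curves $A_1,\ldots,A_n$ and blue closed curves $B_1,\ldots,B_m$ in general position, which may cross themselves, and of pairwise disjoint arcs $\ell_{ab}$, called \emph{links}. The link $\ell_{ab}$ joins $A_a$ to $B_b$. It meets the curves only at its endpoints, and these are not crossing points.
\end{definition}

Let $C$ be a curve of a mesh. The regions of its complement can be given two \emph{shades}, light and dark, so that the shade changes whenever we cross $C$. A \emph{neighbor} of $C$ is a curve of the other color that is disjoint from $C$. Each neighbor has a single shade with respect to $C$. We call $C$ \emph{one-sided} if all of its neighbors have the same shade.

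Suppose that $C$ crosses another curve $C'$ of the same color. The crossings cut $C'$ into an even number of arcs, which are alternately light and dark with respect to $C$. We call these arcs the \emph{lenses of $C$ on $C'$}. A neighbor of $C$ is said to \emph{belong} to the lens on which its link to $C'$ ends. Since links are not crossed, this lens has the same shade as the neighbor.

A stress $\omega$ is \emph{admissible} if $\omega_{ab}=0$ whenever $A_a$ and $B_b$ cross. Given such a stress, we assign to the neighbor $B_b$ of $A_a$ the \emph{weight} $\omega_{ab}(1,y_b)\in F^2$, and to the neighbor $A_a$ of $B_b$ the weight $\omega_{ab}(1,x_a)$. The weights of all neighbors of a curve add up to zero. A lens is \emph{empty} if the neighbors that belong to it have total weight zero.

\begin{lemma}\label{empty}
Let $\omega$ be an admissible stress of a mesh, and suppose that

{\rm (i)} the dark neighbors of every curve have total weight zero, and

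{\rm (ii)} any two crossing curves of the same color can be named $C$ and $C'$ so that all lenses of $C$ on $C'$ are empty.

\noindent Then $\omega=0$.
\end{lemma}

\begin{proof}
On each curve, choose an orientation and a \emph{root} that is neither a crossing nor an endpoint of a link. Let $A_{ab}$ be the arc of $A_a$ from its root to $\ell_{ab}$, and let $B_{ab}$ be the arc of $B_b$ from its root to $\ell_{ab}$. Take the roots as the vertices of $K_{n,m}$, and draw the edge $ab$ along $A_{ab}\cup\ell_{ab}\cup B_{ab}$. Independent edges meet only at crossings of the mesh. Thus, a small perturbation yields a drawing $D$ in which, for $a\ne a'$ and $b\ne b'$, we have
\begin{equation}\label{four}
\cn(ab',a'b)\equiv\cn(A_{ab'},A_{a'b})+\cn(B_{ab'},B_{a'b})+\cn(A_{ab'},B_{a'b})+\cn(A_{a'b},B_{ab'})\pmod 2.
\end{equation}
By Lemma~\ref{parity}, it is enough to show that $Q_D(\omega)=0$.

If $\omega_{ab}\omega_{a'b'}\ne0$, then $A_a$ is disjoint from $B_b$, and $A_{a'}$ is disjoint from $B_{b'}$. So the last two terms of (\ref{four}) contribute nothing to $Q_D(\omega)$. The first term contributes $\sum_{a<a'}(x_a+x_{a'})S(a,a')$, where
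$$S(a,a')=\sum_{b,b'}\omega_{ab}\,\omega_{a'b'}\,(y_b+y_{b'})\,\cn(A_{ab'},A_{a'b}).$$
The second term contributes the analogous sum with the colors interchanged. It remains to prove that $S(a,a')=0$.

This is clear if $A_a$ and $A_{a'}$ are disjoint. Otherwise, since $S(a,a')=S(a',a)$, we can assume by (ii) that the lenses of $A_a$ on $A_{a'}$ are empty. For each crossing $z$ of these two curves, let
$$u_z=\sum_{b:\ z\in A_{a'b}}\omega_{ab}(1,y_b),\qquad u'_z=\sum_{b':\ z\in A_{ab'}}\omega_{a'b'}(1,y_{b'}).$$
As $y_b+y_{b'}$ is the determinant of $(1,y_b)$ and $(1,y_{b'})$, we have $S(a,a')=\sum_z\det(u_z,u'_z)$.

Follow $A_{a'}$ from its root. Between two consecutive crossings, $u_z$ changes by the total weight of a lens, which is zero. Hence, all $u_z$ are equal to the same vector $u$, and
$$S(a,a')=\det\Big(u,\sum_z u'_z\Big).$$
The sum $\sum_z u'_z$ is the total weight of those neighbors $B_{b'}$ of $A_{a'}$ for which $A_{ab'}$ crosses $A_{a'}$ an odd number of times. These are the neighbors whose shade with respect to $A_{a'}$ differs from the shade of the root of $A_a$. By (i), the dark neighbors have total weight zero, and therefore so do the light ones. Thus, $S(a,a')=0$.
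\end{proof}

Conditions (i) and (ii), like admissibility, are linear in $\omega$. By Lemmas~\ref{parity} and~\ref{empty}, any system of homogeneous linear equations that forces a stress to satisfy all three has at least $(m-2)(n-2)$ equations.

For a mesh, let $N$ be the number of red--blue pairs of curves that cross. Let $P$ be the number of pairs of curves of the same color that cross, and let $X$ be the total number of crossings between such pairs.

\begin{lemma}\label{onesided}
If all curves of a mesh are one-sided, then $N+X-2P\ge(m-2)(n-2)$.
\end{lemma}

\begin{proof}
Admissibility takes $N$ equations, and then (i) holds automatically. Suppose that two curves $C$ and $C'$ of the same color cross $2k>0$ times. The neighbors of $C$ belong to the $k$ lenses of one shade, and their total weight is zero. If $k-1$ of these lenses are empty, then all lenses of $C$ on $C'$ are empty. Weights have two coordinates, so this takes $2k-2$ equations. Summing over all crossing pairs, we obtain (ii) with $X-2P$ equations.
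\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of (\ref{upper}), we only need the lower bound. We use induction on $m+n$. It is known that $\cn(C_3\times C_n)=n$ for $n\ge3$~\cite{RB}, and that $\cn(C_4\times C_n)=2n$ for $n\ge4$~\cite{BR,DR}. Let $n\ge m\ge5$, and consider a drawing of $C_m\times C_n$ with $K$ crossings.

Suppose that the edges of some blue cycle take part in at least $n$ crossings. Deleting them leaves a subdivision of $C_{m-1}\times C_n$, so $K\ge(m-3)n+n$, and we are done. Suppose next that the edges of some red cycle take part in at least $m$ crossings. Deleting them leaves a subdivision of $C_m\times C_{n-1}$. This has at least $(m-2)(n-1)$ crossings if $n>m$, and at least $(m-3)m$ crossings if $n=m$. Again, $K\ge(m-2)n$. So we may assume that
\begin{equation}\label{few}
\text{each red cycle has fewer than $m$ crossings, and each blue cycle has fewer than $n$.}
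\end{equation}

Now we turn the drawing into a mesh. If the red and blue edges alternate around $v_{ab}$, then we regard $v_{ab}$ as a crossing of the closed curves $A_a$ and $B_b$. Otherwise, we pull the two curves slightly apart at $v_{ab}$. In either case, we add a short link $\ell_{ab}$ nearby. If the edges of $A_a$ and $B_b$ cross $c_{ab}$ times in the drawing, then the two curves cross $c_{ab}$ or $c_{ab}+1$ times in the mesh, whichever is even. In particular, $c_{ab}\ge1$ if the curves cross, and $c_{ab}\ge3$ if they cross at least four times. Let $H$ be the number of red--blue pairs that cross at least four times. Then
\begin{equation}\label{total}
K\ge N+2H+X.
\end{equation}

Every red curve $A$ is one-sided. Indeed, if it had neighbors of both shades, then each of the other red curves, being linked to both, would cross $A$ at least twice. This would give $2(n-1)\ge m$ crossings, contrary to (\ref{few}). We distinguish two cases, according to the blue curves.

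\medskip
\noindent\emph{Case 1: All blue curves are one-sided.} Call a pair of curves \emph{bad} if they have the same color and cross, or if they have different colors and cross at least four times. There are $P+H$ bad pairs.

\begin{lemma}\label{three}
Among any three red and three blue curves, there is a bad pair.
\end{lemma}

\begin{proof}
Suppose that six such curves contain no bad pair. Let $C,C',C''$ be the three curves of one color, in any order. They are pairwise disjoint, and $C'$ and $C''$ have the same shade with respect to $C$. For otherwise, every curve of the other color in the whole mesh would cross $C$, contrary to (\ref{few}).

Draw $K_{3,3}$ along the six curves, as in the proof of Lemma~\ref{empty}, and add up (\ref{four}) over all pairs of independent edges. The first two terms vanish. The others add up to
$$\sum_{a,b}\ \sum_{a'\ne a,\ b'\ne b}\cn(A_{ab'},B_{a'b}),$$
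where the indices refer to the six chosen curves. Fix $a$ and $b$, and denote the remaining indices by $a',a''$ and $b',b''$. Modulo $2$, the inner sum equals $\cn(\alpha,\beta)$. Here $\alpha$ is an arc of $A_a$ between its links to $B_{b'}$ and $B_{b''}$, and $\beta$ is an arc of $B_b$ between its links to $A_{a'}$ and $A_{a''}$.

The ends of $\alpha$ have the same shade with respect to $B_b$, so $\alpha$ crosses $B_b$ an even number of times. Likewise, $\beta$ crosses $A_a$ an even number of times. Since $A_a$ and $B_b$ have at most two crossings, each of $\alpha$ and $\beta$ contains all or none of them. Hence, $\cn(\alpha,\beta)$ is even. We have drawn $K_{3,3}$ with an even number of crossings between independent edges, which is impossible.
\end{proof}

If there were at most $m-3$ bad pairs, then after deleting one curve from each of them, at least three curves of each color would remain. By Lemma~\ref{three}, this cannot happen, so $P+H\ge m-2$. Combining (\ref{total}) with Lemma~\ref{onesided}, we obtain
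$$K\ge(m-2)(n-2)+2(P+H)\ge(m-2)n.$$

\medskip
\noindent\emph{Case 2: Some blue curve is not one-sided.} Here we use the fact that the links to $A_1,\ldots,A_n$ appear in the same cyclic order on every blue curve.

Let $B$ be a blue curve that is not one-sided. List its neighbors in this cyclic order, and divide the list into maximal \emph{runs} of neighbors of the same shade. Let $r\ge2$ be the number of runs. For an admissible stress, the total weight of all runs is zero. So $2(r-1)$ equations make the weight of every run zero, and then (i) holds for $B$.

Let $B'$ be any other blue curve. Each run spans an arc of $B'$, from the link of its first member to the link of its last member. These $r$ arcs are disjoint, and each of the $r$ gaps between them contains a crossing with $B$. The arc spanned by a run contains an even number $2s$ of crossings with $B$. They bound $s$ lenses of the opposite shade, which cut the run into at most $s+1$ blocks. With at most $2s$ further equations, every block has weight zero. No crossing lies between consecutive members of a block, so the neighbors that belong to any one lens form a union of blocks. Hence, at most
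$$\cn(B,B')-r$$
further equations make all lenses of $B$ on $B'$ empty.

Suppose that $h\ge1$ blue curves are not one-sided, and that they have $r_1\ge\cdots\ge r_h\ge2$ runs. List them in this order, followed by the one-sided blue curves. For $k\le h$, apply the above to the $k$th curve and each of the $m-k$ curves after it. For two one-sided curves of the same color, we need at most as many equations as they have crossings, by the proof of Lemma~\ref{onesided}. Altogether, admissibility, (i), and (ii) are forced by at most $N+X-\sigma$ equations, where
$$\sigma=\sum_{k=1}^h\big((m-k)r_k-2(r_k-1)\big)=2h+\sum_{k=1}^h(m-k-2)r_k.$$
Therefore, $N+X\ge(m-2)(n-2)+\sigma$.

We claim that $\sigma\ge2(m-2)$. If $h\le m-2$, then no term of the last sum is negative, and $\sigma\ge2+2(m-3)$. If $h\ge m-1$, then only the terms with $k\ge m-1$ are negative, and they add up to at least $-3r_2$. Since $m\ge5$, the first two terms add up to at least $(2m-7)r_2\ge3r_2$. Thus, $\sigma\ge2h$, and the claim follows. By (\ref{total}), we conclude that
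$$K\ge N+X\ge(m-2)(n-2)+2(m-2)=(m-2)n.$$
This settles the second case and finishes the induction.
\end{proof}

\section{Proof of Theorem \ref{curves}}\label{seccurves}

The idea is to use every curve twice, once in each color, and to apply Lemma~\ref{onesided} to the resulting mesh.

\begin{proof}[Proof of Theorem \ref{curves}]
Let $\gamma_1,\ldots,\gamma_n$ be the given curves. We can assume that $n\ge3$ and that there are finitely many intersection points. Wherever two curves meet without crossing, we pull them apart, unless this is their last common point. This does not increase the number of intersection points. Now any two curves either touch at their only common point, or cross at each of their common points, of which they have a positive even number.

Let $T$ be the number of touching pairs, and let $E$ be the sum of $\cn(\gamma_i,\gamma_j)-2$ over all crossing pairs. The number of intersection points is
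\begin{equation}\label{points}
T+2\left(\binom n2-T\right)+E=n(n-1)-(T-E).
\end{equation}
All curves that touch $\gamma_i$ lie on the same side of it. Indeed, two curves touching it from opposite sides would be disjoint, as no three curves have a common point.

Pull every touching pair slightly apart. Then replace each $\gamma_i$ by a red simple closed curve $A_i$ and a blue simple closed curve $B_i$, both running very close to it. We let $A_i$ and $B_i$ cross each other at least twice, away from the crossings of the original curves. Near a former touching point of $\gamma_i$ and $\gamma_j$, we let the two copies of each curve change places, so that $A_i$ faces $B_j$ at one spot and $B_i$ faces $A_j$ at another. At these spots we insert the links $\ell_{ij}$ and $\ell_{ji}$. In all other cases, including $i=j$, the curves $A_i$ and $B_j$ cross, and we insert $\ell_{ij}$ next to one of their crossings.

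We have obtained a mesh with $n$ curves of each color. The curves $A_i$ and $B_j$ are disjoint if and only if $\gamma_i$ and $\gamma_j$ touch. Hence, every curve of the mesh is one-sided, and $N=n^2-2T$. For $i\ne j$, each of the pairs $A_i,A_j$ and $B_i,B_j$ has as many crossings as the pair $\gamma_i,\gamma_j$. So $X-2P=2E$, and Lemma~\ref{onesided} gives
$$n^2-2T+2E\ge(n-2)^2,$$
that is, $T-E\le2n-2$. By (\ref{points}), the number of intersection points is at least
$$n(n-1)-(2n-2)=(n-1)(n-2).\qedhere$$
\end{proof}

\end{document}
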